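# Unconditional uniqueness for periodic NLS down to the scaling threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Schrödinger equation with nonlinearity $\lambda|u|^{2k}u$, $\lambda\in\mathbb C$, on a rectangular torus $\mathbb T^d$. Whenever the scaling exponent $s_c=d/2-1/k$ is positive, we prove that distributional solutions in $C_tH^{s_c}$ are unique. In the three remaining cases we prove uniqueness for $s\ge0$ (cubic on $\mathbb T$), $s>3/34$ (quintic on $\mathbb T$) and $s>1/5$ (cubic on $\mathbb T^2$). This proves the unconditional well-posedness conjecture stated by Kishimoto for all $d$ and $k$, endpoints included. In dimensions one and two it goes below the conjectured threshold.

## 1. Introduction

Let $d,k\ge1$ be integers and put $p=2k+1$. Let $\mathbb T^d=\prod_{j}\mathbb R/L_j\mathbb Z$, with arbitrary $L_j>0$. We study
$$
(i\partial_t+\Delta)u=F(u),\tag{1.1}
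$$
where $F$ is a homogeneous polynomial of degree $p$ in $(u,\bar u)$ with complex coefficients. The main example is $F(u)=\lambda|u|^{2k}u$. Put
$$
s_c=\frac d2-\frac1k,\qquad s_e=\frac d2-\frac dp .
$$
Here $s_c$ is the scaling exponent and $s_e$ is the threshold for the embedding $H^s\subset L^p$.

**Definition.** An *$H^s$ solution* on $[0,T]$ is a function
$$u\in C([0,T];H^s)\cap L^p_{\rm loc}((0,T)\times\mathbb T^d)$$
that satisfies (1.1) in the sense of distributions.

For $F=\lambda|u|^{2k}u$ with $\lambda\neq0$, the $L^p_{\rm loc}$ condition says exactly that the nonlinearity is locally integrable. The condition is automatic when $s\ge s_e$.

Kishimoto [K] stated the conjecture that the equation with $F=\lambda|u|^{2k}u$ is unconditionally locally well-posed in $H^s$ for all $s\ge\max\{s_c,s_e\}$.

### Previous results

- Guo, Kwon and Oh [GKO] proved the conjecture for $d=k=1$.
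- Herr and Sohinger [HS] treated the cubic equation on rectangular tori. They obtained $s>7/12$ for $d=2$, $s>4/5$ for $d=3$, and $s>s_c$ for $d\ge4$.
- Kishimoto [K] treated rational tori and $\lambda\in\mathbb C$. He obtained $s>2/5$ for $(d,k)=(2,1)$ and $s>7/10$ for $(d,k)=(3,1)$. For $k\ge2$ or $d\ge4$ he obtained all $s$ with $s>s_c$ and $s\ge s_e$.
- Chen and Holmer [CH1, CH2] and Chen, Shen and Zhang [CSZ] reached $s=s_c$ for the cubic and quintic equations with $s_c\ge1$ and $\lambda=\pm1$.
- Chen, Holmer and Shen [CHS] gave a simpler proof in the energy-critical cases, based on $H^{-1}$ stability. They remark that the stability argument extends to other powers. In the defocusing energy-critical case they also remove the assumption of continuity in time, which we do not attempt.
- Luo and Zheng [LZ1] reached $s=s_c=1/2$ for $(d,k)=(3,1)$ and $\lambda=\pm1$.

### Main result

**Theorem 1.** Assume that
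$$
\begin{cases}
s\ge s_c&\text{if } dk\ge3\ \ (\text{equivalently, } s_c>0),\\
s>1/5&\text{if }(d,k)=(2,1),\\
s>3/34&\text{if }(d,k)=(1,2),\\
s\ge0&\text{if }(d,k)=(1,1).
\end{cases}\tag{1.2}
$$
Then any two $H^s$ solutions of (1.1) on $[0,T]$ with the same initial value coincide. Moreover, for every $\phi_0\in H^s$ there are a neighbourhood $\mathcal U$ of $\phi_0$ and a time $\tau>0$ such that each datum in $\mathcal U$ has an $H^s$ solution on $[0,\tau]$. The solution map $\mathcal U\to C([0,\tau];H^s)$ is Lipschitz.

In the last three cases of (1.2), $s_e$ equals $1/3$, $3/10$ and $1/6$ respectively. The conjecture therefore follows.

**Corollary 2.** For all $d,k\ge1$, on every rectangular torus, (1.1) is unconditionally locally well-posed in $H^s$ for all $s\ge\max\{s_c,s_e\}$. That is, uniqueness holds in the whole space $C([0,T];H^s)$.

The new assertion is uniqueness. The table compares it with the best earlier results known to us.

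| Case | Previously | Theorem 1 |
|---|---|---|
| $d=2$, $k=1$ | $s>2/5$ [K] | $s>1/5$ |
| $d=2$, $k\ge2$, or $d=1$, $k\ge3$ | $s\ge s_e$ [K] | $s\ge s_c$ (here $s_c<s_e$) |
| $d=1$, $k=2$ | $s\ge3/10$ [K] | $s>3/34$ |
| $d=1$, $k=1$ | $s\ge1/6$ [GKO] | $s\ge0$ |
| $d\ge3$, $k\ge3$ | $s>s_c$ [K] | $s\ge s_c$ |
| $d\ge3$, $k\le2$ | $s\ge s_c$ for $\lambda=\pm1$ [CH1, CH2, CSZ, LZ1] | $s\ge s_c$ for every $F$ |

We do not claim that $1/5$ and $3/34$ are optimal. Below $s_e$, it matters that the nonlinearity is an integrable function. For $d=k=1$, Peng [P] constructed nonzero generalized solutions with zero datum that lie in $C_tH^s$ for every $s<1/6$. In that work the cubic term is defined through its Fourier series.

### Method

Section 3 reduces uniqueness to a space-time integrability property. The reduction compares a solution with the local flow in $H^{-s}$. Comparisons in a negative norm are used in [LZ1] and [CHS]. Our version is the classical telescoping error estimate for Lipschitz flows (see [Br]), and it needs no Hamiltonian structure.

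The main work is to show that every solution has the required integrability. At critical regularity we use two devices:

1. A Strichartz inequality in which the forcing term appears linearly and is weighted by the size of the solution (Lemma 7).
2. Truncated norms that are finite for every solution and obey a bound uniform in the truncation (Propositions 9 and 10).

Cutting time into frequency-dependent intervals is an idea from [BGT, KTz]. In Lemma 7 and Proposition 11 our intervals also depend on the solution.

## 2. Tools

The letters $K,M,N$ denote dyadic numbers $\ge1$. The operator $P_{\le N}$ has symbol $\chi(\xi/N)$. Here $\chi$ is smooth and radial, $0\le\chi\le1$, $\chi=1$ on $|\xi|\le1$, and $\chi=0$ on $|\xi|\ge2$. Put $P_1=P_{\le1}$ and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. We write $u_N=P_Nu$, $u_{\le N}=P_{\le N}u$ and $u_{>N}=u-u_{\le N}$. The sharp Fourier projection onto a cube $Q$ is $P_Q$.

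We set $\|\phi\|_{H^\sigma}^2=\sum_\xi\langle\xi\rangle^{2\sigma}|\hat\phi(\xi)|^2$, and $\|\cdot\|_r$ is the norm of $L^r(\mathbb T^d)$. Time intervals $I,J$ are compact and have length at most $1$. Constants may depend on the torus, on $F$ and on the exponents.

### Strichartz estimates

Put
$$p_*=\frac{2(d+2)}d,\qquad\gamma(r)=\frac d2-\frac{d+2}r .$$
If $Q$ is a cube of side $O(N)$ and $p_*<r\le\infty$, then
$$
\|e^{it\Delta}P_Q\phi\|_{L^r(I\times\mathbb T^d)}\lesssim N^{\gamma(r)}\|P_Q\phi\|_2 .\tag{2.1}
$$
This is the theorem of Bourgain–Demeter [BD] and Killip–Vişan [KV], combined with Galilean invariance. By Hölder's inequality, (2.1) also holds for $r=p_*$ with $N^\eta$ in place of $N^{\gamma(r)}$, for any $\eta>0$. For $d=1$ we have Zygmund's estimate [Z]:
$$
\|e^{it\Delta}\phi\|_{L^4(I\times\mathbb T)}\lesssim\|\phi\|_2 .\tag{2.2}
$$

Now let $d=3$. By [BGT] there is $c_0>0$ such that
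$$
\|e^{it\Delta}P_N\|_{L^1\to L^\infty}\lesssim\min(N^3,|t|^{-3/2})\qquad(|t|\le c_0/N),\tag{2.3}
$$
and the same holds with $P_{\le 2N}^2$ in place of $P_N$. The Keel–Tao theorem [KT] then gives, for $|J|\le c_0/N$ and $t_J\in J$,
$$
\begin{aligned}
\|e^{it\Delta}P_N\phi\|_{L^2(J;L^6)}&\lesssim\|P_N\phi\|_2,\\
\Big\|\int_{t_J}^te^{i(t-t')\Delta}P_NG(t')\,dt'\Big\|_{L^2(J;L^6)}&\lesssim\|P_NG\|_{L^2(J;L^{6/5})}.
\end{aligned}\tag{2.4}
$$

### The spaces $Y^\sigma$

We use the spaces of Herr, Tataru and Tzvetkov [HTT]. For $I=[a,b]$ and $g:I\to\mathbb C$, put
$$
\|g\|_{V^2}^2=\sup_{a\le t_0<\dots<t_n\le b}\Big(|g(t_0)|^2+\sum_{j=1}^n|g(t_j)-g(t_{j-1})|^2\Big).
$$
The Banach space $Y^\sigma(I)$ consists of the $v$ whose Fourier coefficients are right-continuous in time and satisfy
$$
\|v\|_{Y^\sigma}^2=\sum_\xi\langle\xi\rangle^{2\sigma}\|e^{it|\xi|^2}\hat v(t,\xi)\|_{V^2}^2<\infty .
$$
Restriction to a subinterval does not increase this norm. The squared norm is additive over disjoint frequency sets. Functions with finitely many Fourier modes are dense. An element with continuous coefficients belongs to $C(I;H^\sigma)$.

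If the coefficients of $v$ are absolutely continuous, Minkowski's inequality gives
$$
\sup_{t\in I}\|v(t)\|_{H^\sigma}\le\|v\|_{Y^\sigma}\le\|v(a)\|_{H^\sigma}+\|(i\partial_t+\Delta)v\|_{L^1(I;H^\sigma)} .\tag{2.5}
$$

Right-continuous $L^2$-valued functions of finite $2$-variation belong to the atomic space $U^r$ for every $r>2$ [HHK]. This gives the standard transfer principle: *(2.1), its version for $r=p_*$, and (2.2) remain true when $e^{it\Delta}\phi$ is replaced by $v\in Y^0$ and the $L^2$ norm by the $Y^0$ norm.*

For $G\in L^1(I\times\mathbb T^d)$, define $\mathcal IG(t)=\int_a^te^{i(t-t')\Delta}G(t')\,dt'$ coefficient by coefficient. Then
$$
\|\mathcal IG\|_{Y^\sigma}\lesssim\sup_z\Big|\int_I\int_{\mathbb T^d}G\bar z\Big|,\tag{2.6}
$$
where $z$ has finitely many modes and $\|z\|_{Y^{-\sigma}}\le1$.

To see this, choose finitely many $\xi$ and a partition for each, and dualize the weighted $\ell^2$ sum of increments. This produces a $z$ for which $e^{it|\xi|^2}\hat z(t,\xi)$ is a step function $\sum_{j\ge0}c_j\mathbf 1_{[t_{j-1},t_j)}$, with $t_{-1}=a$. Such a step function has $V^2$ norm at most $2(\sum|c_j|^2)^{1/2}$, which proves (2.6).

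If $u$ is an $H^s$ solution and $I\subset(0,T)$, then $F(u)\in L^1(I\times\mathbb T^d)$. Hence the coefficients of $u$ are absolutely continuous on $I$, and Duhamel's formula holds for each of them.

## 3. Local theory and a uniqueness criterion

In this section $s$ satisfies (1.2). The first lemma follows the approach of [HTT, KV].

**Lemma 3.** We have $Y^s(I)\subset L^p(I\times\mathbb T^d)$ continuously. Let $\tilde v_j$ denote $v_j$ or $\bar v_j$. For $\sigma\in\{s,-s\}$ and $v_1,\dots,v_p\in Y^s(I)$,
$$
\|\mathcal I(\tilde v_1\cdots\tilde v_p)\|_{Y^\sigma}\lesssim\|v_1\|_{Y^\sigma}\prod_{j=2}^p\|v_j\|_{Y^s}.
$$

*Proof.* For $dk=1$ the embedding follows from (2.2). Otherwise we sum (2.1) over dyadic frequencies, using an exponent $r>\max(p,p_*)$ with $\gamma(r)<s$. If $dk\ge3$, take $r$ slightly below $(d+2)k$. If $dk=2$, take $r$ slightly above $p_*=p+1$.

By (2.6), the embedding and density, both choices of $\sigma$ reduce to the estimate
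$$
\Big|\int_I\int_{\mathbb T^d}\tilde v_0\tilde v_1\cdots\tilde v_p\Big|\lesssim\|v_0\|_{Y^{-s}}\prod_{j=1}^p\|v_j\|_{Y^s}\tag{3.1}
$$
for functions with finitely many modes. If $s=0$, then $dk=1$, and (3.1) follows from Hölder's inequality and (2.2). So let $s>0$.

Replace each $v_j$ by $P_{N_j}v_j$, and let $\Lambda$ be the absolute value of the resulting integral. By symmetry we may assume $N_1\ge\dots\ge N_p$. Then $\Lambda=0$ unless $N_0\lesssim N_1$. Put
$$y_{0,N}=N^{-s}\|P_Nv_0\|_{Y^0},\qquad y_{j,N}=N^s\|P_Nv_j\|_{Y^0}\quad(j\ge1).$$
The $\ell^2$ norms of these sequences are comparable to the norms in (3.1).

Decompose the factors with indices $0$ and $1$ into frequency cubes of side $N_2$. Each cube of one factor interacts with $O(1)$ cubes of the other. We apply Hölder's inequality and the Strichartz estimates to each interacting pair, and sum over the cubes by Cauchy–Schwarz. The exponents are chosen as follows.

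If $dk\le2$, put every factor in $L^{p+1}$. The loss is at most $N_2^{s/2}$, so
$$
\Lambda\lesssim(N_0/N_1)^s\prod_{j\ge2}N_j^{-s/2}\prod_{j\ge0}y_{j,N_j}.
$$

If $dk\ge3$, fix $0<\theta<\min\{1/k,\ s_c/(p-2)\}$ and define $r,m\in(p_*,\infty)$ by
$$3\gamma(r)=s_c-(p-2)\theta,\qquad\gamma(m)=s_c+\theta .$$
Then $3\gamma(r)+(p-2)\gamma(m)=(p-1)s_c$, which is equivalent to $3/r+(p-2)/m=1$. Put the factors $0,1,2$ in $L^r$ and the others in $L^m$. Since $s\ge s_c$, we obtain
$$
\Lambda\lesssim(N_0/N_1)^s\prod_{j\ge3}(N_j/N_2)^\theta\prod_{j\ge0}y_{j,N_j}.
$$

In both cases, sum over $N_4,\dots,N_p$ as geometric series. Then sum over $N_0\lesssim N_1$ and over $N_3\le N_2$ by Schur's test. This proves (3.1). ∎

**Proposition 4.** Let $\phi_0\in H^s$. There are $\delta,\tau\in(0,1]$ and a trigonometric polynomial $\psi=\psi(x)$ with $\|\phi_0-\psi\|_{H^s}<\delta/4$ such that the following holds. For $I=[a,b]$ with $|I|\le\tau$, put
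$$\mathcal B(I)=\{v\in Y^s(I)\cap C(I;H^s):\ \|v-\psi\|_{Y^s(I)}\le\delta\}.$$

(i) If $\|\phi-\psi\|_{H^s}\le\delta/2$, then (1.1) has a solution $v\in\mathcal B(I)$ with $v(a)=\phi$.

(ii) Let $v,w\in\mathcal B(I)$. Suppose that $v$ solves (1.1) and that $(i\partial_t+\Delta)w=F(w)+e$ with $e\in L^1(I;H^s)$. Then, for $\sigma=\pm s$,
$$\sup_{t\in I}\|v(t)-w(t)\|_{H^\sigma}\le2\|v(a)-w(a)\|_{H^\sigma}+2\|e\|_{L^1(I;H^\sigma)} .$$

*Proof.* Let $A=\|\phi_0\|_{H^s}+2$. We choose first $\delta$, then $\psi$, then $\tau$. By (2.5), $\|\psi\|_{Y^s(I)}\le A$ as soon as $\tau\|\Delta\psi\|_{H^s}\le1$.

Let $v,w\in\mathcal B(I)$. Up to conjugations, $F(v)-F(w)$ is a linear combination of products of $v-w$ with $p-1$ factors taken from $\psi$, $v-\psi$ and $w-\psi$. If all these factors are $\psi$, we use (2.5) and the boundedness on $H^\sigma$ of multiplication by a smooth function. Otherwise we use Lemma 3. This gives
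$$
\|\mathcal I(F(v)-F(w))\|_{Y^\sigma}\le(CA^{p-2}\delta+C_\psi\tau)\|v-w\|_{Y^\sigma}\le\tfrac14\|v-w\|_{Y^\sigma}\tag{3.2}
$$
for suitable $\delta$ and $\tau$. Duhamel's formula and (2.5) now give (ii).

For (i), let $\Gamma v=e^{i(t-a)\Delta}\phi-i\mathcal IF(v)$. By (2.5),
$$\|\Gamma\psi-\psi\|_{Y^s}\le\delta/2+\tau\|F(\psi)-\Delta\psi\|_{H^s}\le3\delta/4$$
for small $\tau$. Together with (3.2), this shows that $\Gamma$ is a contraction of $\mathcal B(I)$ into itself. ∎

Proposition 4 proves the existence and Lipschitz dependence in Theorem 1. The next lemma extends (ii) to functions that lie in $\mathcal B$ only piecewise. Its constants do not depend on the number of pieces.

**Lemma 5.** Let $I=[a,b]$ with $|I|\le\tau$. Let $w\in C(I;H^s)$ satisfy $\|w(t)-\psi\|_{H^s}\le\delta/2$ on $I$. Suppose there is a partition $a=t_0<\dots<t_n=b$ with $w\in\mathcal B([t_j,t_{j+1}])$ for each $j$. Suppose also that $(i\partial_t+\Delta)w=F(w)+e$ with $e\in L^1(I;H^s)$. Then every solution $v\in\mathcal B(I)$ satisfies
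$$\|w(b)-v(b)\|_{H^{-s}}\le2\|w(a)-v(a)\|_{H^{-s}}+4\|e\|_{L^1(I;H^{-s})}.$$

*Proof.* Let $v_j\in\mathcal B([t_j,b])$ be the solution with $v_j(t_j)=w(t_j)$. In particular $v_n(b)=w(b)$. Apply Proposition 4(ii) first on $[t_{j+1},b]$ and then on $[t_j,t_{j+1}]$:
$$
\|v_{j+1}(b)-v_j(b)\|_{H^{-s}}\le2\|w(t_{j+1})-v_j(t_{j+1})\|_{H^{-s}}\le4\|e\|_{L^1([t_j,t_{j+1}];H^{-s})}.
$$
Sum over $j$, and add the bound $\|v_0(b)-v(b)\|_{H^{-s}}\le2\|w(a)-v(a)\|_{H^{-s}}$. ∎

Uniqueness for one value of $s$ implies uniqueness for all larger values. From now on we therefore assume:

- $s=s_c$ if $dk\ge3$;
- $s<d/2$, in addition to (1.2), if $dk=2$;
- $s=0$ if $dk=1$.

For $dk\ge2$, define $\beta\in(1,2)$ by
$$\frac1\beta=\frac12+\frac sd ,$$
so that $L^\beta\subset H^{-s}$. Call an $H^s$ solution *regular* if, for every $I\subset(0,T)$,
$$
u\in L^p(I;L^{p\beta})\quad\text{when }dk\ge2,\qquad u\in L^4(I\times\mathbb T)\quad\text{when }dk=1.\tag{3.3}
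$$

**Proposition 6.** Two regular solutions with the same initial value coincide.

*Proof.* Let $u$ be regular, and apply Proposition 4 with $\phi_0=u(0)$. Let $v\in\mathcal B([0,\tau])$ be the solution with $v(0)=\phi_0$. Choose $0<T'<\min(\tau,T)$ such that $\|u(t)-\psi\|_{H^s}\le\delta/2$ on $[0,T']$. We claim that
$$
\|u(b)-v(b)\|_{H^{-s}}\le2\|u(a)-v(a)\|_{H^{-s}}\qquad(0<a<b\le T').\tag{3.4}
$$
Write $I=[a,b]$.

Suppose $dk\ge2$. Take $w=u_{\le N}$, with $N$ so large that $P_{\le N}\psi=\psi$. Then $\|w(t)-\psi\|_{H^s}\le\delta/2$ on $I$, and
$$(i\partial_t+\Delta)(w-\psi)=P_{\le N}F(u)-\Delta\psi\in L^1(I;H^s).$$
By (2.5), $w\in\mathcal B(J)$ for all sufficiently short $J\subset I$. So Lemma 5 applies, with
$$e=P_{\le N}F(u)-F(u_{\le N}).$$
By (3.3), both terms converge to $F(u)$ in $L^1(I;L^\beta)$ as $N\to\infty$. Hence $e\to0$ in $L^1(I;H^{-s})$, and (3.4) follows.

Suppose $dk=1$. By (2.5), (2.6) and (2.2), for $J\subset I$,
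$$\|u-\psi\|_{Y^0(J)}\le\delta/2+|J|\,\|\Delta\psi\|_{H^0}+C\|u\|_{L^4(J\times\mathbb T)}^3 .$$
This is at most $\delta$ when $J$ is short. Lemma 5 with $w=u$ and $e=0$ gives (3.4).

Letting $a\to0$ in (3.4) shows that $u=v$ on $[0,T']$. So two regular solutions with the same datum agree near $t=0$. If their maximal interval of agreement were $[0,t_*]$ with $t_*<T$, the same argument started at $t_*$ would extend it. ∎

It remains to prove that **every $H^s$ solution is regular**. For the rest of the paper, fix an $H^s$ solution $u$ and an interval $I\subset(0,T)$.

## 4. Regularity at the scaling exponent: $dk\ge3$

Here $s=s_c$. Put $\kappa=1/k$. Then
$$
d-\frac d\beta=\kappa,\qquad\frac d\beta-\frac d2=s_c,\qquad(p-1)\kappa=2 .
$$
Define
$$
c_N(t)=N^{s_c}\|u_N(t)\|_2,\qquad\varepsilon_M=\sup_{t\in I}\Big(\sum_{N>M}c_N(t)^2\Big)^{1/2}.
$$
Since $u(I)$ is compact in $H^{s_c}$, we have $\varepsilon_M\to0$ as $M\to\infty$.

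For each $K$, we split $F(u)$ according to whether or not $|u_{\le K}|\ge|u_{>K}|$. This gives
$$
F(u)=F_1+F_2,\qquad|F_1|\lesssim|u_{\le K}|^p,\qquad|F_2|\lesssim|u_{>K}|^p .\tag{4.1}
$$
No constant below depends on $K$. Dependence on $M$ is shown by a subscript.

There are three cases: $s_c\ge1$, $d\le2$, and $(d,k)=(3,1)$.

### 4.1. The case $s_c\ge1$

We have $H^{s_c}\subset L^{dk}$ and $p\beta=p\,dk/(dk-1)$. The inequality $p\beta\le dk$ is equivalent to $2k+2\le dk$, that is, to $s_c\ge1$. So (3.3) holds.

### 4.2. The case $d\le2$

Either $d=1$ and $p\ge7$, or $d=2$ and $p\ge5$. In both cases $p>p_*$. Fix $\rho\in(p_*,p)$ and define $r\in(2,p)$ by
$$\frac1r=\frac1p+\frac12\Big(1-\frac\rho p\Big).$$
Hölder's inequality gives $\|f\|_r^p\le\|f\|_\rho^\rho\|f\|_2^{p-\rho}$. So by (2.1), for $\hat\phi$ supported in $|\xi|\le2N$,
$$
\|e^{it\Delta}\phi\|_{L^p(I;L^r)}\lesssim S_N\|\phi\|_2,\qquad S_N=N^{\frac d2-\frac dr-\frac2p}.\tag{4.2}
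$$

**Lemma 7 (weighted Strichartz inequality).** Let $w\in C(I;L^2)$ have Fourier support in $|\xi|\le2N$, and suppose $(i\partial_t+\Delta)w=G\in L^1(I;L^2)$. Then
$$
\|w\|_{L^p(I;L^r)}^p\lesssim S_N^p\Big(\sup_{t\in I}\|w(t)\|_2^p+\int_I\|w(t)\|_2^{p-1}\|G(t)\|_2\,dt\Big).
$$

*Proof.* Write $I=[a,b]$, fix $\eta>0$ and put $t_0=a$. Given $t_j<b$, put $h_j=\|w(t_j)\|_2+\eta$. Let $t_{j+1}$ be the first time at which
$$\int_{t_j}^{t_{j+1}}\|G\|_2\,dt=h_j/2,$$
and let $t_{j+1}=b$ if there is no such time. The process stops after finitely many steps, because $h_j\ge\eta$.

On $J_j=[t_j,t_{j+1}]$, Duhamel's formula and (4.2) give
$$\|w\|_{L^p(J_j;L^r)}\lesssim S_Nh_j,\qquad\|w(t)\|_2+\eta\ge h_j/2 .$$
For every interval except possibly the last, it follows that
$$
h_j^p=2h_j^{p-1}\int_{J_j}\|G\|_2\,dt\le2^p\int_{J_j}(\|w\|_2+\eta)^{p-1}\|G\|_2\,dt .
$$
For the last interval, use $h_j\le\sup_I\|w\|_2+\eta$. Sum over $j$ and let $\eta\to0$. ∎

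We also need a case of the Jawerth–Franke embedding, which has a short direct proof.

**Lemma 8.** Let $p\le q<\infty$, and let $f_N$ have Fourier support in $|\xi|\le2N$. Then
$$\Big\|\sum_N|f_N|\Big\|_q^p\lesssim\sum_Nx_N^p,\qquad\text{where } x_N=N^{\frac dr-\frac dq}\|f_N\|_r .$$

*Proof.* The left side is at most $p!\sum_{N_1\ge\dots\ge N_p}\|f_{N_1}\cdots f_{N_p}\|_{q/p}$. Since $r<q$, we can fix $0<\eta<\min(1/q,\,1/r-1/q)$. Apply Hölder's inequality with reciprocal exponents $1/q+\eta$ for the first factor, $1/q-\eta$ for the last, and $1/q$ for the others. Bernstein's inequality then gives
$$
\|f_{N_1}\cdots f_{N_p}\|_{q/p}\lesssim(N_p/N_1)^{d\eta}\prod_jx_{N_j}\le(N_p/N_1)^{d\eta}\sum_jx_{N_j}^p .
$$
If one $N_j$ is fixed and $N_1/N_p=2^l$, there are $O((l+1)^{p-1})$ choices for the other frequencies. Summing over $l$ proves the lemma. ∎

**Proposition 9.** If $d\le2$ and $dk\ge3$, then $u\in L^p(I;L^{p\beta})$.

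*Proof.* Put
$$z_N(t)=N^{\frac dr-\frac dp}\|u_N(t)\|_r,\qquad m_N=\int_Iz_N^p\,dt .$$
Apply Lemma 7 to $u_N$. The powers of $N$ are computed from
$$
\big(N^{\frac dr-\frac dp}S_N\big)^p=N^{\frac{pd}2-d-2}=N^{ps_c}N^{\kappa-d}=N^{(p-1)s_c}N^{-d/2},
$$
and we obtain
$$
m_N\le C_uN^{\kappa-d}+C\int_Ic_N(t)^{p-1}N^{-d/2}\|P_NF(u(t))\|_2\,dt .\tag{4.3}
$$

*Step 1: a finite quantity.* By Bernstein's inequality, $N^{-d/2}\|P_NF(u)\|_2\lesssim\|F(u)\|_1$, and this is integrable on $I$. The sum $\sum_Nc_N(t)^{p-1}$ is bounded on $I$, since $p-1\ge2$. Also $\kappa<d$. Hence (4.3) gives $\sum_Nm_N<\infty$. Therefore, for each $K$, the function
$$
W_K(t)=\sum_N\omega_Nz_N(t)^p,\qquad\omega_N=\min(N,K)^\kappa,
$$
is integrable on $I$.

*Step 2: a bound independent of $K$.* Use the splitting (4.1), and apply Lemma 8 with $q=p\beta$ and with $q=p$. Since $d-d/\beta=\kappa$,
$$
\|F_1(t)\|_\beta\lesssim\sum_{N\le K}N^\kappa z_N(t)^p,\qquad\|F_2(t)\|_1\lesssim\sum_{N>K}z_N(t)^p .
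$$
Bernstein's inequality now gives, for every $N$,
$$
\omega_NN^{-d/2}\|P_NF(u)\|_2\lesssim\omega_NN^{-\kappa}\|F_1\|_\beta+\omega_N\|F_2\|_1\le\|F_1\|_\beta+K^\kappa\|F_2\|_1\lesssim W_K .
$$

Multiply (4.3) by $\omega_N$ and sum over $N>M$. The first term is summable uniformly in $K$, because $\omega_NN^{\kappa-d}\le N^{-2s_c}$. The frequencies $N\le M$ contribute at most $M^\kappa\sum_Nm_N$ to $\int_IW_K$. Thus
$$
\int_IW_K\,dt\le C_{u,M}+C\varepsilon_M^{p-1}\int_IW_K\,dt .
$$
Fix $M$ such that $C\varepsilon_M^{p-1}\le1/2$. The integral is finite by Step 1, so $\int_IW_K\le2C_{u,M}$ for all $K$.

Letting $K\to\infty$ gives $\sum_NN^\kappa m_N<\infty$. Lemma 8 with $q=p\beta$ completes the proof. ∎

### 4.3. The case $(d,k)=(3,1)$

For $F=\pm|u|^2u$, the next proposition is due to Luo and Zheng [LZ1]. We give a different proof, based on the truncation used above. The norm of $B^{-1}_{\infty,\infty}$, which we use at high frequencies, also appears in their Euclidean paper [LZ2].

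**Proposition 10.** If $(d,k)=(3,1)$, then $u\in L^2(I;L^6)$, and consequently $u\in L^3(I;L^{9/2})$.

*Proof.* For each $N$, divide $I$ into $\lceil N/c_0\rceil$ equal intervals $J$. Let $t_J\in J$ minimize $\|u_N(t)\|_2$ on $J$. For $t\in J$, put
$$
R_N(t)=e^{i(t-t_J)\Delta}u_N(t_J),\qquad D_NG(t)=-i\int_{t_J}^te^{i(t-t')\Delta}P_NG(t')\,dt' .
$$
Then $u_N=R_N+D_NF(u)$. All time norms below are taken over $I$.

*Linear estimates.* By (2.4) and the choice of $t_J$,
$$
\sum_N\|R_N\|_{L^2L^6}^2\lesssim\sum_N\sum_J\|u_N(t_J)\|_2^2\lesssim|I|^{-1}\sum_NN\|u_N\|_{L^2L^2}^2<\infty .\tag{4.4}
$$
Combining (2.4) with the Littlewood–Paley inequality $\sum_N\|P_Nf\|_{6/5}^2\lesssim\|f\|_{6/5}^2$, and with Bernstein's inequality, gives
$$
\sum_N\|D_NG\|_{L^2L^6}^2\lesssim\|G\|_{L^2L^{6/5}}^2,\qquad\sum_{N\le K}\|D_NG\|_{L^2L^6}^2\lesssim K\|G\|_{L^2L^1}^2 .\tag{4.5}
$$
By (2.3),
$$
N^{-1}\|D_NG(t)\|_\infty\lesssim\int_I\min\big(N^2,N^{-1}|t-t'|^{-3/2}\big)\|G(t')\|_1\,dt' .
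$$
The kernel is even and decreasing in $|t-t'|$, and its integral over $\mathbb R$ does not depend on $N$. So the right side is bounded by a constant times the Hardy–Littlewood maximal function of $\mathbf 1_I\|G\|_1$. Hence
$$
\Big\|\sup_NN^{-1}\|D_NG(t)\|_\infty\Big\|_{L^2_t}\lesssim\|G\|_{L^2L^1}.\tag{4.6}
$$

*The truncated norm.* Put
$$
a_K(t)=\sup_{N>K}N^{-1}\|u_N(t)\|_\infty,\qquad Z_K(t)=\Big(\sum_{N\le K}\|u_N(t)\|_6^2\Big)^{1/2}+K^{1/2}a_K(t).
$$
For fixed $K$, the function $Z_K$ is bounded on $I$, by Bernstein's inequality and $u\in C(I;H^{1/2})$.

Using (4.1), write $u_N=(R_N+D_NF_1)+D_NF_2$. For $N>K$, Bernstein's inequality gives
$$K^{1/2}N^{-1}\|R_N+D_NF_1\|_\infty\lesssim\|R_N+D_NF_1\|_6 .$$
So (4.4)–(4.6) imply
$$
\|Z_K\|_{L^2}\le C_u+C\|F_1\|_{L^2L^{6/5}}+CK^{1/2}\|F_2\|_{L^2L^1}.\tag{4.7}
$$

*Nonlinear estimates.* Let $K>M$ and $g=\sum_{M<N\le K}u_N$. Sobolev embedding gives $\|g\|_3\lesssim\varepsilon_M$, and the Littlewood–Paley inequality gives $\|g\|_6\lesssim Z_K$. Therefore
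$$
\|F_1\|_{6/5}\le C_{u,M}+C\|g\|_3^2\|g\|_6\le C_{u,M}+C\varepsilon_M^2Z_K .
$$
For $F_2$ we put the lowest frequency in $L^\infty$:
$$
\begin{aligned}
\|F_2\|_1&\lesssim\sum_{N_1\ge N_2\ge N_3>K}\|u_{N_1}\|_2\|u_{N_2}\|_2\|u_{N_3}\|_\infty\\
&\lesssim a_K\sum_{N_1\ge N_2>K}(N_2/N_1)^{1/2}c_{N_1}c_{N_2}\lesssim\varepsilon_M^2a_K .
\end{aligned}
$$
This is a case of the refined Sobolev inequality of Gérard, Meyer and Oru.

Inserting these bounds in (4.7) gives
$$\|Z_K\|_{L^2}\le C_{u,M}+C\varepsilon_M^2\|Z_K\|_{L^2}.$$
Fix $M$ large, absorb the last term, and let $K\to\infty$. We obtain $\sum_N\|u_N\|_{L^2L^6}^2<\infty$, so $u\in L^2L^6$. Finally, $\|u\|_{9/2}^3\le\|u\|_3\|u\|_6^2$ and $u\in L^\infty L^3$, so $u\in L^3L^{9/2}$. ∎

Since $\beta=3/2$ in this case, Proposition 10 gives (3.3).

## 5. Regularity in the mass-critical cases: $dk=2$

Here $p=1+4/d$ and $p_*=p+1$. Implicit constants in this section may depend on $u$.

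**Proposition 11.** If $dk=2$, $s<d/2$ and (1.2) holds, then $u\in L^p(I;L^{p\beta})$.

*Proof.* *Step 1: a frequency-localized bound.* Suppose that $u\in L^r(I\times\mathbb T^d)$ for some $r\in[p,p+1]$. Put
$$
\alpha(r)=\frac{rs}p+\frac d2(p+1-r)>0,\qquad E(r,\rho)=\frac{\rho-2}{p-1}\,\alpha(r)-\rho s .
$$
We claim that, for $2\le\rho\le p+1$ and every $\eta>0$,
$$
\|u_N\|_{L^\rho(I\times\mathbb T^d)}^\rho\lesssim N^{E(r,\rho)+\eta}.\tag{5.1}
$$

Let $\nu=r/p$. Then $F(u)\in L^\nu(I\times\mathbb T^d)$, and the conjugate exponent $\nu'$ lies in $[p+1,\infty]$. Since $dp=d+4$,
$$\nu\big(s+\gamma(\nu')\big)=\nu s+d+2-\tfrac{d+4}2\,\nu=\alpha(r).$$
Divide $I$ into $\lceil N^{\alpha(r)}\rceil$ intervals $J$ that carry equal shares of $\iint|F(u)|^\nu$. On each of them,
$$\|F(u)\|_{L^\nu(J\times\mathbb T^d)}\lesssim N^{-s-\gamma(\nu')}.$$
By Duhamel's formula, (2.6) and the $L^{\nu'}$ Strichartz estimate,
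$$
\|u_N\|_{Y^0(J)}\lesssim N^{-s}+N^{\gamma(\nu')+\eta}\|F(u)\|_{L^\nu(J\times\mathbb T^d)}\lesssim N^{-s+\eta}.
$$
Apply the $L^{p+1}$ Strichartz estimate on each $J$ and sum the $(p+1)$-th powers. After renaming $\eta$, this is (5.1) for $\rho=p+1$. The case $\rho=2$ follows from $u\in C(I;H^s)$. Hölder's inequality gives the intermediate values of $\rho$.

*Step 2: iteration.* The inequality $E(r,r)<0$ is equivalent to
$$
s>\frac{dp}2\cdot\frac{(p+1-r)(r-2)}{r\,(p^2-p+2-r)} .\tag{5.2}
$$
For $p\in\{3,5\}$, the numerator decreases and the denominator increases on $[p,p+1]$. So the right side is largest at $r=p$, where it equals
$$
\frac{d(p-2)}{2(p^2-2p+2)}=\begin{cases}1/5,&(d,p)=(2,3),\\3/34,&(d,p)=(1,5).\end{cases}
$$
By (1.2), inequality (5.2) holds on all of $[p,p+1]$. By uniform continuity there is $h>0$ such that
$$E\big(r,\min(r+h,p+1)\big)<0\qquad\text{for all }r\in[p,p+1].$$

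Summing (5.1) over $N$ shows that $u\in L^r$ implies $u\in L^{\min(r+h,\,p+1)}$. We start from $u\in L^p$ and reach $u\in L^{p+1}$ after finitely many steps. Then (5.1) with $r=\rho=p+1$ gives
$$\|u_N\|_{L^{p+1}(I\times\mathbb T^d)}\lesssim N^{\frac sp-s+\eta}.$$

*Step 3: conclusion.* If $p\beta\le p+1$, we are done. Otherwise use Hölder's inequality in time and Bernstein's inequality in space. Since $d/(p\beta)=(d/2+s)/p$,
$$
\|u_N\|_{L^p(I;L^{p\beta})}\lesssim N^{\frac d{p+1}-\frac{d/2+s}p+\frac sp-s+\eta}=N^{\frac2{p(p+1)}-s+\eta}.
$$
The number $2/(p(p+1))$ equals $1/6<1/5$ for $p=3$, and $1/15<3/34$ for $p=5$. So the sum over $N$ converges when $\eta$ is small. ∎

## 6. Regularity for the cubic equation on the circle: $dk=1$

Here one integration by parts in time suffices. It is the basic step of the normal form method of [GKO], applied to the $L^4$ norm.

**Proposition 12.** Let $d=1$, $u\in C(I;L^2)$ and $(i\partial_t+\Delta)u=G\in L^1(I\times\mathbb T)$. Put $A=\sup_I\|u\|_2$. Then
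$$\|u\|_{L^4(I\times\mathbb T)}^4\lesssim A^4+A^3\|G\|_{L^1(I\times\mathbb T)} .$$

*Proof.* Write the frequencies as $\mu n$, with $n\in\mathbb Z$ and $\mu=2\pi/L_1$. Put $a_n(t)=e^{it\mu^2n^2}\widehat{u_{\le N}}(t,\mu n)$. These functions are absolutely continuous, and only finitely many are nonzero. Uniformly in $N$,
$$\|a(t)\|_{\ell^2}\lesssim A,\qquad\|a'(t)\|_{\ell^\infty}\lesssim\|G(t)\|_1 .$$
Expanding the fourth power gives
$$
\|u_{\le N}\|_{L^4(I\times\mathbb T)}^4=C\sum_{n,j,l}\int_Ie^{-2i\mu^2jlt}\,a_n\,\overline{a_{n+j}}\,a_{n+j+l}\,\overline{a_{n+l}}\,dt .
$$
The terms with $jl=0$ contribute $O(A^4)$. In the other terms we integrate by parts in $t$, which gains a factor $O(1/|jl|)$.

Let $h_j=1/|j|$ for $j\ne0$ and $h_0=0$, so that $h\in\ell^{4/3}$. For any bounded sequence $g$, the Cauchy–Schwarz and Young inequalities give
$$
\sum_{n,j,l}h_jh_l\,|a_na_{n+j}a_{n+l}\,g_{n+j+l}|\le\|g\|_{\ell^\infty}\|a\|_{\ell^2}\big\||a|*h\big\|_{\ell^4}^2\lesssim\|g\|_{\ell^\infty}A^3 .
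$$
By translating $n$ and changing the signs of $j$ and $l$, the same bound holds with $g$ in any of the four positions.

Take $g=a$ for the boundary terms, and $g=a'$ for the terms containing a derivative. This proves the estimate for $u_{\le N}$, uniformly in $N$. Fatou's lemma completes the proof. ∎

Taking $G=F(u)$ gives (3.3) for $dk=1$.

**Proof of Theorem 1.** Existence and Lipschitz dependence follow from Proposition 4. For the values of $s$ fixed before (3.3), every $H^s$ solution is regular, by Section 4.1 and Propositions 9–12. Proposition 6 gives uniqueness for those values, and hence for every $s$ satisfying (1.2). ∎
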